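\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amsthm,amsmath}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Prob}[Th]{Problem}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Stanley's bounds for the free energy]{Stanley's Ising and spherical bounds hold for the free energy of every $O(N)$ ferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1968 Stanley suggested that the classical $O(N)$ ferromagnet is bounded on one side by the Ising model and on the other side by the spherical model. We prove this for the free energy. If $Z_N$ is the partition function with spins of length $\sqrt N$, and $F_\infty$ is the free energy of the spherical model, then
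$$F_\infty\leq \frac{1}{N}\ln Z_N\leq \ln Z_1$$
for every $N$, every finite graph, and all non-negative couplings and fields. The upper bound for $N=2$ is a consequence of a theorem of Aizenman and Simon.

We also show that the spherical limit is attained at rate $O(1/N)$ per vertex at every temperature, uniformly in the volume, and that on vertex-transitive graphs the spherical model bounds the internal energy as well. The corresponding question for critical temperatures is not settled here.
\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a finite set. By a \emph{ferromagnet} on $V$ we mean a symmetric matrix $J=(J_{uv})$ with non-negative entries and zero diagonal, together with a vector $h=(h_u)$ of non-negative fields. Let $\sigma$ be the uniform probability measure on the sphere of radius $\sqrt N$ in $\R^N$. The partition function of the $O(N)$ model is
$$Z_N(J,h)=\int \exp\Big(\sum_{\{u,v\}}J_{uv}\,s_u\cdot s_v+\sqrt N\sum_u h_us_u^1\Big)\prod_{u\in V}d\sigma(s_u),$$
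where $s^1,\dots,s^N$ are the coordinates of $s$. The values $N=1,2,3$ give the Ising, plane rotor and classical Heisenberg models. We write $\langle\cdot\rangle$ for the expectation in the associated Gibbs measure, and put
$$F_N(J,h)=\frac1N\ln Z_N(J,h),\qquad C^{(N)}_{uv}=\frac1N\langle s_u\cdot s_v\rangle .$$
We call $F_N$ the free energy, omitting the customary factor $-1/\beta$.

H. E. Stanley \cite{St2} discovered that as $N\to\infty$ the model turns into the exactly solvable spherical model of T. H. Berlin and M. Kac \cite{BK}. A rigorous proof was given by M. Kac and C. J. Thompson \cite{KT}. Without translation invariance one needs a separate Lagrange multiplier at each vertex, as was pointed out by H. J. F. Knops \cite{Kn}.

\begin{Def}
For a diagonal matrix $\Lambda=\operatorname{diag}(\lambda_u)$ such that $\Lambda-J$ is positive definite, let
$$\Phi(\Lambda)=\frac12\Big(\Tr(\Lambda-I)-\ln\det(\Lambda-J)+h^T(\Lambda-J)^{-1}h\Big).$$
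The \emph{spherical free energy} is $F_\infty(J,h)=\inf_\Lambda\Phi(\Lambda)$.
\end{Def}

From high temperature series Stanley \cite{St1,St2} observed that the properties of the model appear to vary monotonically with $N$. He suggested that the Heisenberg model is therefore enclosed between the Ising model and the spherical model. His main interest was in critical quantities. In this paper we study the question for the free energy at all temperatures.

\begin{Prob}[Stanley's bounds for the free energy]\label{problem}
Is it true that $F_\infty\leq F_N\leq F_1$ for every ferromagnet and every $N$?
\end{Prob}

The closest earlier result concerns two components.

\begin{Th}[M. Aizenman and B. Simon \cite{AS}]\label{AS}
For every ferromagnet with $h=0$ and all $u,v\in V$ we have $C^{(2)}_{uv}\leq C^{(1)}_{uv}$.
\end{Th}

Since $\partial F_N/\partial J_{uv}=C^{(N)}_{uv}$, this gives $F_2\leq F_1$. The proof rests on Ginibre's inequality \cite{Gi}, whose analogue for $N\geq3$ is false \cite{Sy}. On the spherical side, the infrared bound of J. Fr\"ohlich, B. Simon and T. Spencer \cite{FSS} shows that the critical temperature of the nearest neighbor model on $\mathbb Z^d$ is at least the spherical one. That method requires reflection positivity, so it says nothing about general graphs or general couplings.

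Our main theorem solves Problem~\ref{problem}.

\begin{Th}\label{main}
For every ferromagnet $(J,h)$ and every $N\geq1$ we have
$$F_\infty(J,h)\leq F_N(J,h)\leq F_1(J,h).$$
\end{Th}

There is no error term, so the inequalities pass to every thermodynamic limit. For instance, the zero field free energy of the Heisenberg model on $\mathbb Z^2$ lies between the formulas of Berlin--Kac and Onsager. The upper bound is attained at $N=1$. The next theorem shows that the lower bound is also the best one that does not depend on $N$, and it gives a quantitative form of the spherical limit on arbitrary graphs.

\begin{Th}\label{rate}
There is an absolute constant $c$ such that for every ferromagnet and every $N\geq3$ we have
$$0\leq F_N(J,h)-F_\infty(J,h)\leq\frac1N\sum_{u\in V}\Big(c+\ln\Big(1+h_u+\sum_vJ_{uv}\Big)\Big).$$
\end{Th}

In particular, the error per vertex is $O(1/N)$ even at the critical point.
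\medskip

In the presence of symmetry the lower bound survives differentiation with respect to the inverse temperature.

\begin{Th}\label{energy}
Suppose that $J$ is invariant under a transitive group of permutations of $V$. Then for every $N\geq1$ and $\beta>0$ we have
$$\frac{d}{d\beta}F_N(\beta J,0)\geq\frac{d}{d\beta}F_\infty(\beta J,0).$$
\end{Th}

\begin{Rem}
The sign of the couplings matters. On a triangle with all couplings equal to $-\beta$, the ratio $F_1/\beta$ tends to $1$ as $\beta\to\infty$, while $F_2/\beta$ and $F_\infty/\beta$ tend to $3/2$. So both halves of Theorem~\ref{main} can fail for frustrated systems.
\end{Rem}

\begin{Rem}
Our results do not cover all of Stanley's picture. We do not prove that $F_{N+1}\leq F_N$ for $N\geq2$. Nor do we compare individual correlations or critical temperatures.
\end{Rem}

Both inequalities of Theorem~\ref{main} come from a chain of models along which the partition function is monotone. Each step changes the distribution of a single spin. For the upper bound the sphere is replaced by the inscribed cube $\{-1,1\}^N$, and the chain ends in $N$ disjoint copies of the Ising model. For $N=2$ this is the replacement used in \cite{AS}. In higher dimension we work with two coordinates at a time, which avoids any non-abelian correlation inequality. For the lower bound the sphere is replaced by a Gaussian weight. The procedure of removing one variable at a time with the help of real zeros is that of L. Gurvits's proof \cite{Gu} of the van der Waerden and Schrijver inequalities. In our case the real zeros are Lee--Yang zeros.
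\bigskip

\textbf{Plan of the paper.} Section~\ref{prelim} removes the external field and collects the facts that we need about hyperbolic polynomials. In Section~\ref{zeros} we establish a concavity property of the partition function. The Ising bound is proved in Section~\ref{upper}. Section~\ref{lower} contains the spherical bound and the proofs of Theorems~\ref{rate} and~\ref{energy}.
\bigskip

\textbf{A shortcut for the first reading.} Section~\ref{upper} is independent of Section~\ref{zeros}, and Section~\ref{lower} uses only Corollary~\ref{concave} from it. One may therefore accept that corollary and go directly to the last two sections.

\section{Preliminaries}\label{prelim}

\subsection{The external field and the spherical minimizer}

Given $(J,h)$, add a new vertex $g$ to $V$, and extend $J$ to a matrix $J^+$ by $J^+_{ug}=h_u$. This is the usual ghost vertex.

\begin{Prop}\label{ghost}
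(a) For $1\leq N\leq\infty$ we have $F_N(J,h)=F_N(J^+,0)$.\\
(b) If $h=0$, then $\Phi$ has a unique minimizer $\Lambda$. The matrix $G=(\Lambda-J)^{-1}$ satisfies
$$G_{uu}=1\qquad\mbox{and}\qquad\lambda_u=1+\sum_vJ_{uv}G_{uv}\leq1+\sum_vJ_{uv}.$$
\end{Prop}

\begin{proof}
(a) For finite $N$, orthogonal invariance allows us to fix $s_g=(\sqrt N,0,\dots,0)$. For $N=\infty$ put $\kappa=\lambda_g-h^T(\Lambda-J)^{-1}h$. The extended matrix $\Lambda^+-J^+$ is positive definite if and only if $\Lambda-J$ is positive definite and $\kappa>0$. Its determinant is $\kappa\det(\Lambda-J)$. So the function to be minimized for $(J^+,0)$ is $\Phi(\Lambda)+\frac12(\kappa-1-\ln\kappa)$, and the minimum of the last term is $0$.
\medskip

\noindent (b) With $A=\Lambda-J$ we have $2\Phi=\Tr A-\ln\det A-|V|$. This function is strictly convex, and it tends to infinity if an eigenvalue of $A$ tends to $0$ or to $\infty$. Hence there is a unique minimizer. The equation $\partial\Phi/\partial\lambda_u=0$ says that $G_{uu}=1$. The formula for $\lambda_u$ is a diagonal entry of $AG=I$, and $|G_{uv}|\leq1$ since $G$ is positive definite.
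\end{proof}

\subsection{Hyperbolic and stable polynomials}

A real homogeneous polynomial $p$ of degree $d$ is \emph{hyperbolic} with respect to a real vector $e$ if $p(e)\neq0$ and $\tau\mapsto p(\xi+\tau e)$ has only real roots for every real $\xi$. It is \emph{strictly hyperbolic} if these roots are distinct whenever $\xi$ is not a multiple of $e$. We use two classical theorems.

\begin{Th}[L. G\aa rding \cite{Ga}]\label{Garding}
Let $p$ be hyperbolic with respect to $e$, and let $\Gamma$ be the connected component of $e$ in the set of real points where $p\neq0$. Then $p(\xi+i\eta)\neq0$ for all real $\xi$ and all $\eta\in\Gamma$.
\end{Th}

\begin{Th}[W. Nuij \cite{Nu}]\label{Nuij}
Among the real homogeneous polynomials of degree $d$, those which are strictly hyperbolic with respect to $e$ form an open set. Every polynomial of degree $d$ which is hyperbolic with respect to $e$ lies in the closure of this set.
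\end{Th}

On $\R^N$ consider the Lorentz form $q(\xi)=(\xi^1)^2-(\xi^2)^2-\dots-(\xi^N)^2$. In $(\R^N)^V$ let
$$K=\{x:\ x_u^1>0\mbox{ and }q(x_u)>0\mbox{ for all }u\in V\}.$$
This is an open convex cone. From now on $e\in K$ is the vector with $e_u=(1,0,\dots,0)$ for all $u$, and $\partial_e$ is the derivative in direction $e$.

\begin{Def}
A real polynomial $P$ on $(\R^N)^V$ is \emph{$K$--stable} if $P(x+iy)\neq0$ for all real $x$ and all $y\in K$.
\end{Def}

For $P$ of degree $d$, let $P^{\rm top}$ be its homogeneous part of degree $d$, and let $\widehat P(x,w)=w^dP(x/w)$. Thus $\widehat P(x,0)=P^{\rm top}(x)$.

\begin{Prop}\label{stable}
(a) A non-zero limit of $K$--stable polynomials of bounded degree is $K$--stable.\\
(b) If $P$ is $K$--stable, then $\tau\mapsto P(x+\tau y)$ has only real roots for all real $x$ and $y\in K$. Moreover, $P^{\rm top}$ has no zero in $K$.\\
(c) $P$ is $K$--stable if and only if $\widehat P$ is hyperbolic with respect to $(e,0)$ and $P^{\rm top}$ has no zero in $K$.\\
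(d) If $P$ is $K$--stable and non-constant, then $\partial_eP$ is $K$--stable.
\end{Prop}

\begin{proof}
Part (a) is Hurwitz's theorem. The first claim of (b) follows from the definition and complex conjugation. By (a), the polynomial $P^{\rm top}(x)=\lim_{r\to\infty}r^{-d}P(rx)$ is $K$--stable, so $i^dP^{\rm top}(y)=P^{\rm top}(iy)\neq0$ for $y\in K$.

Part (b), applied to $P$ and $P^{\rm top}$, gives the `only if' part of (c). The converse follows from Theorem~\ref{Garding}, because the connected set $K\times\{0\}$ lies in $\Gamma$.

For (d), let $z=x+iy$ with $y\in K$. The polynomial $\tau\mapsto P(z+\tau e)$ has degree $d$, and all of its roots lie in the open lower half-plane. By the Gauss--Lucas theorem its derivative does not vanish at $0$.
\end{proof}

\section{Zeros and concavity}\label{zeros}

For $z\in\mathbb C^V$ let
$$Y_J(z)=\int\exp\Big(\sum_{\{u,v\}}J_{uv}\,s_u\cdot s_v+\sum_uz_us_u^1\Big)\prod_ud\sigma(s_u).$$
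We need the Lee--Yang property of $Y_J$. For $N=1$ it is due to T. D. Lee and C. N. Yang \cite{LY}, and for $N=2,3$ see \cite{SF,DN,LS}. We do not know a published reference for $N\geq4$ on general graphs, so we include a proof that works for all $N$. The domain defined by $K$ extends the one used by E. H. Lieb and A. D. Sokal \cite{LS} for $N=2$. The device of running a heat flow backwards from a multiple zero is familiar in one variable from work on the de Bruijn--Newman constant \cite{CSV}.

Let $\partial_u$ be the gradient with respect to $x_u$, and consider the second order operator
$$\LL=\frac12\sum_{\{u,v\}}J_{uv}\,q(\partial_u+\partial_v).$$

\begin{Lemma}\label{quadratic}
If $Q$ is a $K$--stable quadratic form with $Q(e)>0$, then $\LL Q\geq0$.
\end{Lemma}

\begin{proof}
Write $Q(x,y)$ for the associated symmetric bilinear form. By Proposition~\ref{stable}(b), $Q$ is positive on $K$, and
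\begin{equation}\label{rcs}
Q(x,y)^2\geq Q(x)Q(y)
\end{equation}
for all real $x$ and $y\in K$. Hence $Q(x,y)$ has no zero on the connected set $K\times K$, and so it is positive there. By continuity, \eqref{rcs} holds for $y\in\overline K$, and $Q(x,y)\geq0$ on $\overline K\times\overline K$.

Fix $u\neq v$. Let $f_a$ be the vector whose blocks at $u$ and $v$ are both the $a$-th unit vector of $\R^N$, and whose other blocks are zero. Put $Q_{ab}=Q(f_a,f_b)$. Then
$$\frac12\,q(\partial_u+\partial_v)Q=Q_{11}-\sum_{a\geq2}Q_{aa}.$$
The vector $f_1+\sum_{a\geq2}c_af_a$ lies in $\overline K$ whenever $\sum c_a^2\leq1$. Pairing these vectors with $f_1$ we obtain $\sum_{a\geq2}Q_{1a}^2\leq Q_{11}^2$. Together with \eqref{rcs} this gives
$$Q_{11}\sum_{a\geq2}Q_{aa}\leq\sum_{a\geq2}Q_{1a}^2\leq Q_{11}^2,$$
which settles the case $Q_{11}>0$. If $Q_{11}=0$, then $-Q_{aa}=Q(f_1+f_a,f_1-f_a)\geq0$ for every $a\geq2$, and we are done again.
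\end{proof}

\begin{Lemma}\label{flow}
If $P$ is $K$--stable, then so is $\exp(-\LL)P$.
\end{Lemma}

\begin{proof}
Let $\LL_\varepsilon=\LL+\varepsilon\partial_e^2$ with $\varepsilon>0$. The operators $\exp(-t\LL)$ and $\exp(-t\LL_\varepsilon)$ do not change the top homogeneous part of a polynomial. So by Proposition~\ref{stable}(a) it is enough to prove the claim with $\LL_\varepsilon$ in place of $\LL$, for a dense set of $K$--stable polynomials of each degree.

First replace $P(x)$ by $P(x+\delta(e\cdot x)e)$ with a small $\delta>0$. This substitution maps $\overline K\setminus\{0\}$ into $K$. Therefore the new polynomial is $K$--stable, and its top part has no zero in $\overline K\setminus\{0\}$. The latter property persists under small perturbations of the coefficients. By Theorem~\ref{Nuij} and Proposition~\ref{stable}(c), we may thus assume that $\widehat P$ is strictly hyperbolic with respect to $(e,0)$.

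Let $P_t=\exp(-t\LL_\varepsilon)P$. By Proposition~\ref{stable}(c) it suffices to show that $\widehat{P_t}$ is strictly hyperbolic for all $t\geq0$. Suppose not. As strict hyperbolicity is an open condition, there is a first time $T>0$ at which it fails. The polynomials $P_t$ are $K$--stable for $t<T$, and hence also for $t=T$. So $\widehat{P_T}$ has a multiple real root on some line of direction $(e,0)$ which misses the origin. This line is not contained in the hyperplane $w=0$, since $\widehat{P_T}$ agrees with $\widehat P$ there. Consequently there is a real $x_0$ such that $\tau=0$ is a root of $P_T(x_0+\tau e)$ of multiplicity $m\geq2$.

Let $H$ be the lowest non-zero homogeneous part of $x\mapsto P_T(x_0+x)$. It is the limit of $\eta^{-\deg H}P_T(x_0+\eta x)$ as $\eta\searrow0$, so it is $K$--stable. In particular $H(e)\neq0$, which shows that $\deg H=m$. Since $\LL_\varepsilon$ is homogeneous of order two and has constant coefficients,
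$$\eta^{-m}P_{T-\eta^2}(x_0+\eta x)=\exp(\LL_\varepsilon)\big[\eta^{-m}P_T(x_0+\eta x)\big]\longrightarrow\exp(\LL_\varepsilon)H.$$
Hence $\exp(\LL_\varepsilon)H$ is $K$--stable too. Put $Q=\partial_e^{m-2}H$. By Proposition~\ref{stable}(d), both the quadratic form $Q$ and the polynomial
$$\partial_e^{m-2}\exp(\LL_\varepsilon)H=Q+\LL_\varepsilon Q$$
are $K$--stable. Changing the sign if necessary, we may assume that $Q(e)>0$. By Lemma~\ref{quadratic} the constant $\LL_\varepsilon Q=\LL Q+2\varepsilon Q(e)$ is positive. But then the restriction of $Q+\LL_\varepsilon Q$ to the line $\tau e$, namely $Q(e)\tau^2+\LL_\varepsilon Q$, has non-real roots. This contradicts Proposition~\ref{stable}(b).
\end{proof}

\begin{Prop}\label{LY}
The function $Y_J$ is a locally uniform limit of polynomials which do not vanish when $\Re z_u>0$ for all $u$.
\end{Prop}

\begin{proof}
For $\xi\in\mathbb C^N$ write $\tilde\xi=(-i\xi^1,\xi^2,\dots,\xi^N)$, so that $\tilde\xi\cdot\tilde\xi=-q(\xi)$. The product formula for the Bessel function of order $N/2-1$, all of whose zeros are real \cite[Chapter XV]{Wa}, says that
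\begin{equation}\label{bessel}
\int\exp(y\cdot s)\,d\sigma(s)=\prod_{l\geq1}\Big(1+\frac{N\,y\cdot y}{j_l^2}\Big)\qquad(y\in\mathbb C^N),
\end{equation}
where $j_1,j_2,\dots$ are the positive zeros. Therefore
$$R(x)=\int\exp\Big(\sum_u\tilde x_u\cdot s_u\Big)\prod_ud\sigma(s_u)$$
is the locally uniform limit of the polynomials $R_k(x)=\prod_u\prod_{l\leq k}(1-Nq(x_u)/j_l^2)$. Each factor has two real roots on every real line of direction $e$, and its top part has no zero in $K$. By Proposition~\ref{stable}(c) the factors are $K$--stable, and hence so is $R_k$. By Lemma~\ref{flow}, so is $\exp(-\LL)R_k$.

From \eqref{bessel} we also get $|R_k(x)|\leq\exp(\sqrt N\sum_u|x_u|)$ for complex $x$. By Cauchy's estimates, on a given compact set all partial derivatives of $R_k$ of order $r$ are bounded by $M^{r+1}$, with $M$ independent of $k$ and $r$. It follows that $\exp(-\LL)R_k\to\exp(-\LL)R$ locally uniformly.

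The operator $-q(\partial_u+\partial_v)$ multiplies the integrand of $R$ by $|s_u+s_v|^2=2N+2s_u\cdot s_v$. So the substitution $x_u=(iz_u,0,\dots,0)$ turns $\exp(-\LL)R$ into a positive constant times $Y_J(z)$. If $\Re z_u>0$ for all $u$, then the imaginary part of this $x$ lies in $K$.
\end{proof}

\begin{Cor}\label{concave}
Let $b\in[0,\infty)^V$. For $v\in V$ and $t>0$ put $m_v(t)=\frac{\partial\ln Y_J}{\partial z_v}(tb)$.\\
(a) We have $m_v(t)\geq0$ and $t\,m_v'(t)\leq m_v(t)$.\\
(b) The function $\rho\mapsto\ln Y_J(\sqrt\rho\,b)$ is concave on $[0,\infty)$.
\end{Cor}

\begin{proof}
By continuity we may assume that all $b_u$ are positive. Let $D$ be the product of the open right half-planes. By Proposition~\ref{LY} and Hurwitz's theorem, $Y_J$ has no zero in $D$. If a polynomial $p$ has no zero in $D$, then factoring it in the variable $z_v$ shows that $\Re\frac{\partial p/\partial z_v}{p}\geq0$ on $D$. This inequality passes to the limit. Hence $m_v$ extends to a holomorphic function on the right half-plane with non-negative real part, and it is real on the positive axis. The Schwarz--Pick lemma gives $|m_v'(t)|\leq m_v(t)/t$, which proves (a).

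By (a) the function $m_v(t)/t$ is non-increasing. The derivative of the function in (b) is $\sum_vb_vm_v(\sqrt\rho)/(2\sqrt\rho)$, so it is non-increasing as well.
\end{proof}

\section{Proof of the Ising bound}\label{upper}

In this section $N\geq2$. Let $\mathbf 1=(1,\dots,1)\in\R^N$.

\begin{Lemma}\label{diagonal}
Let $(s_v)_{v\in U}$ be finitely many independent random vectors, each of them uniform either on the sphere of radius $\sqrt N$ or on $\{-1,1\}^N$. Let $J_{vw}\geq0$ and $b_v\geq0$, and for $y\in\R^N$ put
$$W(y)=\mathbb E\exp\Big(\sum_{\{v,w\}}J_{vw}\,s_v\cdot s_w+\sum_vb_v\,y\cdot s_v\Big).$$
Then $W(y)\leq W(\mathbf 1)$ whenever $|y|^2=N$, with equality for every $y\in\{-1,1\}^N$.
\end{Lemma}

\begin{proof}
Fix two coordinates, say the first two, and write $y^1+iy^2=r\exp(i(\theta+\pi/4))$ with $r\geq0$. We claim that, for fixed $r$ and $y^3,\dots,y^N$, the function $W$ is maximal at $\theta=0$.

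Condition on the coordinates $s_v^3,\dots,s_v^N$ of all the spins. Then
$$s_v^1+is_v^2=r_v\exp(i(\theta_v+\pi/4)),$$
where the numbers $r_v\geq0$ are determined by the conditioning and the angles $\theta_v$ are independent. For a spherical spin $\theta_v$ is uniform on the circle. For a cubical spin it is uniform on $\{0,\pi/2,\pi,3\pi/2\}$. In both cases $\mathbb E\exp(ik\theta_v)\in\{0,1\}$ for every integer $k$. Up to a positive factor which does not depend on $\theta$, the conditional expectation equals
$$\mathbb E\exp\Big(\sum_{\{v,w\}}J_{vw}r_vr_w\cos(\theta_v-\theta_w)+\sum_vb_vrr_v\cos(\theta-\theta_v)\Big).$$
Write each cosine as the average of two characters and expand the exponential. All coefficients are non-negative, so after integration we get an absolutely convergent series $\sum_kc_k\exp(ik\theta)$ with $c_k\geq0$. Its value is at most $\sum_kc_k$, which is the value at $\theta=0$. Averaging over the conditioning proves the claim.

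We have shown that $W$ does not decrease if two coordinates of $y$ are both replaced by their quadratic mean. Among the maximizers of $W$ on the sphere $|y|^2=N$, choose one with the largest sum of coordinates. The above replacement strictly increases this sum, unless the two coordinates are equal and non-negative. Hence the chosen maximizer is $\mathbf 1$.

Finally, both spin distributions are invariant under sign changes of the coordinates. So is $W$, and therefore it is constant on $\{-1,1\}^N$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{main}]
By Proposition~\ref{ghost}(a) we may assume that $h=0$. For $S\subseteq V$ let $Z^S$ be the partition function of the model in which the spins in $S$ are uniform on $\{-1,1\}^N$ and the other spins have distribution $\sigma$. Let $u\notin S$. Apply Lemma~\ref{diagonal} with $U=V\setminus\{u\}$ and $b_v=J_{uv}$. We get
$$Z^S=\int W(y)\,d\sigma(y)\leq W(\mathbf 1)=Z^{S\cup\{u\}}.$$
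Hence $Z_N=Z^{\emptyset}\leq Z^V$. For $S=V$ the $N$ coordinates form independent copies of the Ising model, so $Z^V=Z_1^N$.
\end{proof}

\section{Proof of the spherical bound}\label{lower}

Let $\gamma$ be the standard Gaussian measure on $\R^N$, and for real $\lambda$ let
$$d\nu_\lambda(s)=\exp\Big(-\frac{\lambda-1}{2}\,(|s|^2-N)\Big)\,d\gamma(s).$$
We do not normalize this measure.

\begin{proof}[Proof of the lower bound in Theorem~\ref{main}]
Again we may assume that $h=0$. Let $V=\{1,\dots,n\}$. We choose $\lambda_1,\dots,\lambda_n$ one after the other so that the integrals
$$I_k=\int\exp\Big(\sum_{\{u,v\}}J_{uv}\,s_u\cdot s_v\Big)\prod_{u\leq k}d\nu_{\lambda_u}(s_u)\prod_{u>k}d\sigma(s_u)$$
satisfy $Z_N=I_0\geq I_1\geq\dots\geq I_n$.

Suppose that $\lambda_1,\dots,\lambda_{k-1}$ have been chosen. Let $S=\{1,\dots,k-1\}$, and let $A$ be the $S\times S$ block of $\Lambda-J$. This matrix is positive definite. Indeed, otherwise the integral over the spins in $S$ would diverge for all values of the other spins, whereas $I_{k-1}\leq Z_N<\infty$. The off-diagonal entries of $A$ are non-positive, so $A^{-1}$ has non-negative entries. To see this, write $A=a(I-M)$ with a large $a$, and expand $(I-M)^{-1}$ in a geometric series.

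Integrating out the spins in $S$ produces a positive constant times
$$\exp\Big(\frac12\sum_{v,w\geq k}B_{vw}\,s_v\cdot s_w\Big),\qquad\mbox{where}\quad B_{vw}=\sum_{u,u'\in S}J_{vu}(A^{-1})_{uu'}J_{u'w}\geq0.$$
The terms with $v=w>k$ are constant on the sphere. Now integrate out the spins $s_v$ with $v>k$ as well. By orthogonal invariance the result depends only on $\rho=|s_k|^2$, and it has the form
$$W(\rho)=\mathrm{const}\cdot\exp(B_{kk}\rho/2)\,Y_{J'}(\sqrt\rho\,b).$$
Here $J'_{vw}=J_{vw}+B_{vw}$ for distinct $v,w>k$, and $b_v=J_{kv}+B_{kv}$. (For $k=n$ the last factor is $1$.) By Corollary~\ref{concave}(b) the function $\ln W$ is concave. Set $\lambda_k=1+2W'(N)/W(N)$. The tangent line of $\ln W$ at $N$ gives
$$W(\rho)\leq W(N)\exp\Big(\frac{\lambda_k-1}{2}\,(\rho-N)\Big).$$
Consequently
$$I_k=\int W(|s|^2)\,d\nu_{\lambda_k}(s)\leq W(N)\int d\gamma=W(N)=I_{k-1}.$$

At the end of the process $I_n$ is a finite Gaussian integral. Therefore $\Lambda-J$ is positive definite, and
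$$Z_N\geq I_n=\exp\Big(\frac N2\Tr(\Lambda-I)\Big)\det(\Lambda-J)^{-N/2}=\exp(N\Phi(\Lambda))\geq\exp(NF_\infty).$$
This completes the proof of Theorem~\ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rate}]
Only the second inequality remains to be shown. We work with $(J^+,0)$. Let $\Lambda$ and $G$ be as in Proposition~\ref{ghost}(b) for this system. Let $p$ be the density of the centered Gaussian family $(s_u)$ whose $N$ coordinates are independent, each with covariance matrix $G$. Let $\gamma_0=(2\pi)^{-N/2}\exp(-N/2)$ be the value of the standard Gaussian density on the sphere. If $|s_u|^2=N$ for all $u$, then
$$\exp\Big(\sum_{\{u,v\}}J^+_{uv}\,s_u\cdot s_v\Big)=\exp(N\Phi(\Lambda))\,\gamma_0^{-|V|-1}\,p(s).$$
Hence
\begin{equation}\label{ratio}
\exp(N(F_N-F_\infty))=\int p(s)\prod_{u\in V\cup\{g\}}\frac{d\sigma(s_u)}{\gamma_0}.
\end{equation}
Order the vertices starting with $g$, and write $p$ as the product of the conditional densities $p_u$ of $s_u$ given the earlier spins. Since $G_{gg}=1$, the density $p_g$ equals $\gamma_0$ on the sphere. For $u\in V$, the density $p_u$ is Gaussian with covariance $a_uI$. Here $a_u\geq1/\lambda_u$, because $1/\lambda_u$ is the conditional variance given all the other spins.

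Let $\chi_k$ be the density of the chi-squared distribution with $k$ degrees of freedom. In polar coordinates we see that $\int p_u\,d\sigma/\gamma_0$ is the conditional density of $|s_u|^2$ at $N$, divided by $\chi_N(N)$. Split $s_u$ into its component in the direction of the conditional mean and the orthogonal part. Then $|s_u|^2$ is a sum of two independent variables, one of which is $a_u$ times a chi-squared variable with $N-1$ degrees of freedom. So, whatever the earlier spins are,
$$\int p_u\,\frac{d\sigma}{\gamma_0}\leq\lambda_u\,\frac{\max\chi_{N-1}}{\chi_N(N)}.$$
The fraction is finite for $N\geq3$, and it tends to $1$ by Stirling's formula. Thus it is at most $\exp(c)$ for an absolute constant $c$. We now integrate \eqref{ratio} in the reverse order of the vertices, and use $\lambda_u\leq1+h_u+\sum_vJ_{uv}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{energy}]
It is enough to consider $\beta=1$. Write $C=C^{(N)}$. By transitivity, the numbers $\Delta=\sum_vJ_{uv}$ and $\lambda=1+\sum_vJ_{uv}C_{uv}$ do not depend on $u$. Similarly, the unique minimizer of $\Phi$ is a scalar matrix $\lambda_*I$, where $\lambda_*>\Delta$. The derivative of $F_N(\beta J,0)$ at $\beta=1$ is $\frac{|V|}2(\lambda-1)$. By the stationarity of $\Phi$ and Proposition~\ref{ghost}(b), the derivative of $F_\infty(\beta J,0)$ is $\frac12\Tr(JG)=\frac{|V|}2(\lambda_*-1)$. So we have to show that $\lambda\geq\lambda_*$.

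Fix $u\neq w$, and let $X=\sum_vJ_{uv}s_v$. Integration by parts on the sphere of $s_u$ gives
\begin{equation}\label{parts}
\frac{N-1}{N}\langle s_u\cdot s_w\rangle=\langle X\cdot s_w\rangle-\frac1N\langle(s_u\cdot X)(s_u\cdot s_w)\rangle.
\end{equation}
For $N=1$ this is trivially true. Let $f(t)$ be the value of $C_{uw}$ after all couplings at $u$ have been multiplied by $t$. Then
$$\frac1N\langle(s_u\cdot X)(s_u\cdot s_w)\rangle=f'(1)+N(\lambda-1)f(1),$$
and \eqref{parts} becomes
$$N\Big(\lambda C_{uw}-\sum_vJ_{uv}C_{vw}\Big)=f(1)-f'(1).$$
By fixing $s_u=(\sqrt N,0,\dots,0)$ we see that $\sqrt Nf$ is the function $m_w$ of Corollary~\ref{concave} for the model on $V\setminus\{u\}$ with $b_v=\sqrt NJ_{uv}$. Hence $C_{uw}\geq0$ and $f(1)-f'(1)\geq0$. The diagonal entries of $(\lambda I-J)C$ equal $1$ by the definition of $\lambda$. Altogether
$$(\lambda I-J)\,C\geq I\qquad\mbox{entrywise.}$$
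Summing a column we get $(\lambda-\Delta)\sum_vC_{vw}\geq1$, so $\lambda>\Delta$. Therefore $(\lambda I-J)^{-1}$ has non-negative entries, and $C\geq(\lambda I-J)^{-1}$ entrywise. Taking traces,
$$\Tr(\lambda I-J)^{-1}\leq|V|=\Tr(\lambda_*I-J)^{-1}.$$
The function $t\mapsto\Tr(tI-J)^{-1}$ is strictly decreasing for $t>\Delta$, and so $\lambda\geq\lambda_*$.
\end{proof}

\end{document}
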